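\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{qst}[thm]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}^2}}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Knotted tori with the same exterior]{Infinitely many knotted tori with the same exterior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\emph{Abstract}: The exterior of a knotted torus in a 4-manifold does not determine the torus, not even up to finitely many possibilities. We construct infinitely many tori in $S^4$ that have diffeomorphic exteriors and are pairwise topologically inequivalent. Genus one was the remaining case of the knot complement problem for closed orientable surfaces in $S^4$. We also construct infinitely many topologically isotopic and smoothly inequivalent tori in $3\CP\#19\CPbar$ whose exteriors are simply connected and diffeomorphic.

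\section{Introduction and main results.}\label{Introduction}

We work in the smooth category, except where homeomorphisms are mentioned explicitly. This paper concerns the knot complement problem in dimension four: how many different surfaces can have the same exterior? We use the following terminology.

\begin{definition}\label{Definition Equivalence} Let $\Sigma$ and $\Sigma'$ be closed connected orientable surfaces embedded in a closed connected 4-manifold $X$.

$\bullet$ The exterior of $\Sigma$ is the compact 4-manifold $X\setminus \interior\nu(\Sigma)$, where $\nu(\Sigma)$ is a closed tubular neighborhood.

$\bullet$ The two surfaces are smoothly (topologically) equivalent if there is a diffeomorphism (homeomorphism) of pairs $(X,\Sigma)\to(X,\Sigma')$. The map need not preserve any orientation.

$\bullet$ They are topologically isotopic if there is such a homeomorphism that is isotopic to the identity of $X$.
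\end{definition}

A knot in $S^3$ is determined by its exterior, by the theorem of Gordon-Luecke \cite{GL}. For a 2-sphere in $S^4$, Gluck proved that the exterior leaves at most two possibilities \cite{Gluck}, and Gordon showed that two can occur \cite{Gordon}. A surface of genus at least two is determined by its exterior, because the boundary of the exterior is a circle bundle in only one way; see Proposition \ref{Proposition Higher Genus}.

Neither argument applies to tori. The boundary of the exterior is then a 3-torus, and it can be filled with $T^2\times D^2$ in infinitely many ways. Such fillings have been studied by Montesinos \cite{Montesinos}, Iwase \cite{Iwase} and Larson \cite{Larson}, and many of them are known to give back $S^4$. This alone does not produce different tori, since the fillings may be permuted by diffeomorphisms of the exterior. To our knowledge, it has remained undecided whether the exterior determines a torus up to finite ambiguity. Our first result shows that it does not.

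\begin{thm}\label{Theorem A} Let $X$ be $S^4$, or any other closed connected 4-manifold. There is an infinite set of tori
\begin{equation}\label{Family A}\{T_k\subset X\mid k=0,1,2,\dots\},\end{equation}
each contained in a 4-ball, with the following properties.
\begin{enumerate}
\item Their exteriors are pairwise diffeomorphic.
\item They are pairwise topologically inequivalent.
\end{enumerate}
\end{thm}

Thus the largest number of smoothly inequivalent orientable surfaces of genus $g$ in $S^4$ that share an exterior is two for $g=0$, infinite for $g=1$, and one for $g\geq 2$.

The closest precedents concern properly embedded disks. Infinite families of disks with a common exterior were found by Plotnick \cite{Plotnick} and Suciu \cite{Suciu} in higher-dimensional balls, and by Abe-Tange \cite{AT} in the 4-ball. From that line of work we borrow the idea of using a group with infinitely many inequivalent normal generators. For a closed torus there is a further constraint: all these generators must lie in one peripheral subgroup, so they must commute with each other.

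The tori (\ref{Family A}) are told apart by the fundamental group. Our second result shows that the exterior also fails to determine a torus within a single topological isotopy class, where no such invariant is available.

\begin{thm}\label{Theorem B} There is an infinite set of tori of self-intersection zero
\begin{equation}\label{Family B}\{T'_n\subset 3\CP\#19\CPbar\mid n=0,1,2,\dots\}\end{equation}
with the following properties.
\begin{enumerate}
\item Their exteriors are simply connected and pairwise diffeomorphic.
\item They are pairwise topologically isotopic.
\item They are pairwise smoothly inequivalent.
\end{enumerate}
\end{thm}

In many families of exotic surfaces the exteriors are already non-diffeomorphic. This is so for the 2-links of Bais-Benyahia-Malech-Torres \cite{BBMT}, for Miyazawa's projective planes in $S^4$ \cite{Miyazawa}, and for the 2-links in $S^4$ of the recent preprint \cite{Brunnian}. Baraglia \cite{Baraglia} found surfaces with diffeomorphic exteriors that are topologically but not smoothly isotopic. His surfaces are images of one another under ambient diffeomorphisms, whereas the tori (\ref{Family B}) are not.

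Both theorems are built on the idea behind the construction in \cite{BBMT}. There, surgery on loops collapses infinitely many 4-manifolds to a single standard one, which is recognized by means of a trick of Moishezon. The spheres dual to the surgeries remember the manifold they came from. We fix the manifold instead and vary the surgery. The result is again always the same standard manifold, and the dual tori remember which surgery was performed.

Two natural cases are not settled here. The first would combine our two theorems.

\begin{qst} Are there topologically isotopic and smoothly inequivalent tori in $S^4$ with diffeomorphic exteriors?\end{qst}

The second concerns Klein bottles of normal Euler number zero. The boundary of their exterior also has infinitely many circle fibrations.

\begin{qst} Can infinitely many inequivalent Klein bottles in $S^4$ share an exterior?\end{qst}

Section \ref{Section Recipe} reduces both theorems to statements about fillings and outlines the construction. The exterior for Theorem \ref{Theorem A} is built and studied in Sections \ref{Section Moishezon}--\ref{Section Meridians}, and the one for Theorem \ref{Theorem B} in Sections \ref{Section Block}--\ref{Section Isotopy}. The proofs are assembled in Section \ref{Section Proofs}.

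\section{Recipe for tori with a common exterior.}\label{Section Recipe}

\subsection{Fillings and their cores.}\label{Section Fillings}

We first recall the standard reason why surfaces of higher genus play no role.

\begin{proposition}\label{Proposition Higher Genus} Two closed connected orientable surfaces of genus at least two in a closed oriented 4-manifold are smoothly equivalent if their exteriors are diffeomorphic.
\end{proposition}

\begin{proof} The boundaries of the exteriors are circle bundles over surfaces of genus at least two. A diffeomorphism between two such bundles is isotopic to one that maps fibers to fibers \cite{Waldhausen}. Since $O(2)\hookrightarrow\mathrm{Diff}(S^1)$ is a homotopy equivalence, a further isotopy makes it linear on the fibers. It then extends over the normal disk bundles and preserves the zero sections.
\end{proof}

\begin{definition}\label{Definition Filling} Let $Y$ be a compact connected 4-manifold with $\partial Y=T^3$. A slope is a primitive class $v\in H_1(\partial Y;\Z)$. The filling
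\begin{equation*}Y(v)=Y\cup (T^2\times D^2)\end{equation*}
is obtained by identifying $\{p\}\times\partial D^2$ with $v$. Its core is the torus $T_v=T^2\times\{0\}$. The peripheral subgroup $P\subset\pi_1(Y)$ is the image of $\pi_1(\partial Y)$.
\end{definition}

The pair $(Y(v),T_v)$ depends only on $\pm v$, and the exterior of $T_v$ is $Y$. We write $v$ also for the corresponding element of $P$.

\begin{lemma}\label{Lemma Necessary} Let $v$ and $w$ be slopes.
\begin{enumerate}
\item If $(Y(v),T_v)$ and $(Y(w),T_w)$ are diffeomorphic, then there is a diffeomorphism $\varphi:Y\to Y$ whose restriction to $\partial Y$ sends $v$ to $\pm w$.
\item If they are homeomorphic, then there is an automorphism $\alpha$ of $\pi_1(Y)$ with $\alpha(P)=P$ and $\alpha(v)=w^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof} The first clause follows from the uniqueness of tubular neighborhoods.

For the second, let $f$ be a homeomorphism of pairs. Choose tubular neighborhoods $\nu$ of $T_v$ and $\nu_1,\nu_2$ of $T_w$ with $\nu_2\subset f(\nu)\subset\nu_1$. The inclusion of $\nu_2\setminus T_w$ in $\nu_1\setminus T_w$ is a homotopy equivalence. Hence
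\begin{equation*}f_*:\pi_1(\nu\setminus T_v)\to\pi_1(\nu_1\setminus T_w)\end{equation*}
is onto, and it is an isomorphism because both groups are $\Z^3$. It covers the isomorphism $\pi_1(T_v)\to\pi_1(T_w)$ induced by $f$. It therefore matches the kernels of the two projections, which are generated by $v$ and $w$. Both complements deformation retract to $Y$, and we take $\alpha$ to be induced by the restriction of $f$ to them.
\end{proof}

\subsection{Strategy to construct the tori.}\label{Section Strategy}

We need a manifold $Y$ with infinitely many diffeomorphic fillings, but with too few symmetries to permute the corresponding slopes. Steps (a)--(c) achieve this for Theorem \ref{Theorem A}, and steps (d)--(f) for Theorem \ref{Theorem B}.

\begin{enumerate}[(a)]
\item Given two loops $m$ and $\ell$ in a closed 4-manifold $Z$, build a manifold $V$ whose fillings include a surgery on each of the loops $m\ell^k$. This is Moishezon's trick, carried out for all $k$ at once.
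\item Arrange that $\ell=g^2$, and that the presentation of $\pi_1(Z)$ collapses once $m$ and $g$ commute. Surgery on $m\ell^k$ turns $m$ into a power of $g$, and the result is $S^4$.
\item In $\pi_1(V)$ the element $m$ commutes with $g^2$ but not with $g$. Use a linear representation to single out $m$ among the elements $m\ell^k$.
\item Remove a fiber from an elliptic $K3$ surface. Perform knot surgery on two tori that contain the same curve $a$ of the fiber, and call the result $W$.
\item Show that filling $W$ along any slope contained in the fiber splits off a copy of $S^2\times S^2$, which dissolves both knot surgeries.
\item Use Seiberg-Witten invariants to show that every diffeomorphism of $W$ preserves $\pm a$. Up to sign, the intersection number of the slope with $a$ is then an invariant of the core.
\end{enumerate}

\section{Building blocks and auxiliary results.}\label{Section Results}

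The symbol $\approx$ stands for diffeomorphism. We will often use that homotopic embeddings of a closed 1-manifold in a 4-manifold are isotopic.

\subsection{Surgeries on infinitely many loops as fillings of one manifold.}\label{Section Moishezon}

Write the 2-torus as $T^2=\Sigma_0\cup\Delta$, where $\Delta$ is a disk and $\Sigma_0$ is a punctured torus. Let $m,\ell\subset\Sigma_0$ be simple closed curves that meet transversally in one point. Given an embedding of $\Sigma_0\times D^2$ in a closed oriented 4-manifold $Z$, we define
\begin{equation}\label{Manifold V}V=\big(Z\setminus\interior(\Sigma_0\times D^2)\big)\cup(\Delta\times D^2),\end{equation}
where $\partial\Delta\times D^2$ is glued to $\partial\Sigma_0\times D^2$ by the identity. The boundary of $V$ is
\begin{equation*}(\Sigma_0\times S^1)\cup(\Delta\times S^1)=T^2\times S^1.\end{equation*}
The second clause below is a form of the trick in \cite[Lemma 13]{Moishezon}; see also \cite[Lemma 3]{Gompf} and \cite[Section 3.1]{BBMT}. What matters for us is that $V$ does not depend on the curve $v$.

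\begin{lemma}\label{Lemma Moishezon} The manifold (\ref{Manifold V}) has the following properties.
\begin{enumerate}
\item Its fundamental group is $\pi_1(Z)/\langle\langle[m,\ell]\rangle\rangle$, and its peripheral subgroup is generated by $m$ and $\ell$.
\item For every non-separating simple closed curve $v\subset\Sigma_0$, the filling $V(v)$ is diffeomorphic to the result of a surgery on $Z$ along the loop $v\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof} The submanifold $\Sigma_0\times D^2$ is a regular neighborhood of a graph, so removing it does not change $\pi_1(Z)$. The 2-handle $\Delta\times D^2$ is attached along $[m,\ell]$. The $S^1$ factor of $\partial V$ bounds the cocore of this handle. This proves the first clause.

Let $A=v\times I\subset\Sigma_0$ be an annular neighborhood of $v$. The solid torus with boundary $T^2$ and meridian $v$ is the union of a 2-handle $D^2\times I$, attached along $A$, and a 3-ball $B$. The sphere $\partial B$ is the union of $\Delta$ and the disk
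\begin{equation*}\Delta'=(\Sigma_0\setminus\interior A)\cup(D^2\times\partial I).\end{equation*}
Thus $V(v)$ is obtained from $Z$ by replacing $\Sigma_0\times D^2$ with
\begin{equation}\label{Replacement}(\Delta\times D^2)\cup(B\times S^1)\cup(D^2\times I\times S^1).\end{equation}
The ball $B$ is a product cobordism from $\Delta$ to $\Delta'$ relative to their common boundary. Hence the union of the first two pieces of (\ref{Replacement}) is diffeomorphic to $\Delta'\times D^2$, relative to the boundary. We can therefore rewrite (\ref{Replacement}) as
\begin{equation*}\big((\Sigma_0\setminus\interior A)\times D^2\big)\cup\big(D^2\times\partial(I\times D^2)\big).\end{equation*}
This is $\Sigma_0\times D^2$ with $v\times(I\times D^2)$ replaced by $D^2\times\partial(I\times D^2)$, which is a surgery along $v$.
\end{proof}

\subsection{A group and a representation.}\label{Section Group}

Let $S$ and $U$ be the $4\times4$ permutation matrices of the transpositions $(12)$ and $(23)$. Write $\R^8=L\oplus L'$ with $L=L'=\R^4$, and consider the block matrices
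\begin{equation}\label{Matrices}
\mathsf{M}=\begin{pmatrix}U&0\\0&2US\end{pmatrix},\qquad
\mathsf{G}=\begin{pmatrix}2S&0\\0&\frac12S\end{pmatrix},\qquad
\mathsf{Y}_1=\begin{pmatrix}0&I\\I&0\end{pmatrix}.\end{equation}
Since $S^2=U^2=I$, they satisfy $\mathsf{Y}_1\mathsf{M}\mathsf{Y}_1^{-1}=\mathsf{M}\mathsf{G}$, as well as
\begin{equation}\label{Identities}
\mathsf{G}^2=\begin{pmatrix}4I&0\\0&\frac14I\end{pmatrix},\qquad
\mathsf{M}\mathsf{G}\mathsf{M}^{-1}\mathsf{G}^{-1}=\begin{pmatrix}(US)^2&0\\0&(US)^2\end{pmatrix}.\end{equation}
Both $\mathsf{Y}_1$ and $[\mathsf{M},\mathsf{G}]$ belong to the group $A_8$ of even permutation matrices. The commutator is non-trivial, because $US$ has order three.

Complete $\mathsf{Y}_1$ to a generating set $\mathsf{Y}_1,\dots,\mathsf{Y}_r$ of $A_8$. As $A_8$ is simple, each $\mathsf{Y}_i$ is a product of conjugates of $[\mathsf{M},\mathsf{G}]^{\pm1}$ by elements of $A_8$. We can thus choose words $w_1,\dots,w_r$ in the letters $m,g,y_1,\dots,y_r$ such that
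\begin{itemize}
\item each $w_i$ is a product of conjugates of $[m,g]^{\pm1}$, and
\item $w_i(\mathsf{M},\mathsf{G},\mathsf{Y}_1,\dots,\mathsf{Y}_r)=\mathsf{Y}_i$.
\end{itemize}
We define
\begin{equation}\label{Presentation}\Gamma=\langle m,g,y_1,\dots,y_r\mid y_1my_1^{-1}=mg,\ \ y_i=w_i\text{ for }i=1,\dots,r\rangle,\end{equation}
and we set
\begin{equation}\label{Group pi}\ell=g^2,\qquad\pi=\Gamma/\langle\langle[m,\ell]\rangle\rangle.\end{equation}
The matrices above satisfy the relations (\ref{Presentation}), and $\mathsf{G}^2$ commutes with $\mathsf{M}$. They therefore define a representation
\begin{equation}\label{Representation}\rho:\pi\to GL_8(\R),\qquad\rho(m)=\mathsf{M},\quad\rho(g)=\mathsf{G},\quad\rho(y_i)=\mathsf{Y}_i.\end{equation}
The abelianization of $\pi$ is infinite cyclic and generated by $m$. The other generators map to zero in it.

\subsection{The 4-sphere as a result of infinitely many fillings.}\label{Section Sphere}

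Let $H$ be an orientable 5-dimensional handlebody with one 0-handle, a 1-handle for each generator of (\ref{Presentation}), and a 2-handle for each relation. The framings are arbitrary. Put $Z=\partial H$. Since $H$ is obtained from $Z\times I$ by adding handles of index at least three, we have $\pi_1(Z)=\Gamma$.

Embed a wedge of two circles in $Z$ that represent $m$ and $\ell=g^2$. Identify its regular neighborhood with $\Sigma_0\times D^2$, so that the two circles are the curves $m$ and $\ell$ of Section \ref{Section Moishezon}. From now on $V$ denotes the resulting manifold (\ref{Manifold V}). Its fundamental group is $\pi$ by Lemma \ref{Lemma Moishezon}.

For $k\in\Z$, let $v_k\subset\Sigma_0$ be the simple closed curve that represents $m\ell^k$. It is the image of $m$ under a power of the Dehn twist about $\ell$.

\begin{proposition}\label{Proposition Sphere} For every $k\in\Z$, there is a diffeomorphism $V(v_k)\approx S^4$.\end{proposition}

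\begin{proof} By Lemma \ref{Lemma Moishezon}, the filling $V(v_k)$ is the boundary of a handlebody $H_k$ that is obtained from $H$ by attaching a 2-handle along $v_k$. After an isotopy of $v_k$ in $Z$, this handle is attached to the union of the 0- and 1-handles along the word $mg^{2k}$.

We cancel handles as in \cite{AC}. The attaching circles lie in a 4-manifold, so they can be isotoped to realize any words in their homotopy classes. The letter $m$ occurs once in $mg^{2k}$, and hence the new 2-handle cancels the 1-handle $m$. The other 2-handles are then attached along the words obtained by substituting $m=g^{-2k}$.

This substitution makes $[m,g]$ freely trivial, and with it every word $w_i$. The relator $y_iw_i^{-1}$ becomes $y_i$, so its 2-handle cancels the 1-handle $y_i$. There remain the 1-handle $g$ and the 2-handle of the relator $y_1my_1^{-1}g^{-1}m^{-1}$, which now reads $g^{-1}$. These cancel as well, and $H_k\approx D^5$.
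\end{proof}

\subsection{Inequivalent meridians.}\label{Section Meridians}

The first relation in (\ref{Presentation}) says that multiplying $m$ by a certain square root of $\ell$ does not change its conjugacy class. No other element $m\ell^j$ has this property. We prove this in a free product with an arbitrary group $\Lambda$, which will be the fundamental group of the ambient manifold.

\begin{lemma}\label{Lemma Root} Let $j\in\Z$, and let $h\in\Lambda*\pi$ satisfy $h^2=\ell^{\delta}$ with $\delta=\pm1$. If $m\ell^jh$ is conjugate to $m\ell^j$, then $j=0$.\end{lemma}

\begin{proof} Extend (\ref{Representation}) trivially over $\Lambda$. The matrix
\begin{equation*}\rho(m\ell^j)=\begin{pmatrix}2^{2j}U&0\\0&2^{1-2j}US\end{pmatrix}\end{equation*}
has four eigenvalues of modulus $2^{2j}$ and four of modulus $2^{1-2j}$.

The matrix $\rho(h)$ commutes with $\rho(\ell)=\mathsf{G}^2$, so it preserves the eigenspace $L$. Its square acts on $L$ as $4^{\delta}I$, whence $|\det(\rho(h)|_L)|=2^{4\delta}$. It follows that $\rho(m\ell^jh)$ preserves $L$ and that
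\begin{equation}\label{Determinant}|\det(\rho(m\ell^jh)|_L)|=2^{8j+4\delta}.\end{equation}

If $m\ell^jh$ is conjugate to $m\ell^j$, then this determinant is a product of four eigenvalues of $\rho(m\ell^j)$. Suppose that $i$ of them have modulus $2^{1-2j}$. Comparing exponents with (\ref{Determinant}) gives
\begin{equation*}8j+4\delta=2j(4-i)+i(1-2j),\qquad\text{that is,}\qquad i(1-4j)=4\delta.\end{equation*}
The odd integer $1-4j$ thus divides $4$, so it equals $\pm1$. This forces $j=0$.
\end{proof}

\begin{proposition}\label{Proposition Meridians} Let $P\subset\Lambda*\pi$ be the subgroup generated by $m$ and $\ell$. If an automorphism $\alpha$ of $\Lambda*\pi$ satisfies $\alpha(P)=P$ and $\alpha(m\ell^k)=(m\ell^{k'})^{\pm1}$, then $|k|=|k'|$.\end{proposition}

\begin{proof} The subgroup $P$ is abelian. In the abelianization of $\Lambda*\pi$, the element $m$ has infinite order and $\ell$ vanishes. Hence the intersection of $P$ with the commutator subgroup is $\langle\ell\rangle$, which is infinite cyclic by (\ref{Identities}). It follows that $\alpha(\ell)=\ell^{\delta}$ with $\delta=\pm1$.

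Write $\alpha(m\ell^k)=(m\ell^{k'})^{\varepsilon}$ with $\varepsilon=\pm1$. Then
\begin{equation*}\alpha(m^{\varepsilon})=m\ell^j,\qquad\text{where } j=k'-\varepsilon\delta k.\end{equation*}
The element $mg$ is conjugate to $m$ by (\ref{Presentation}). Taking inverses, we see that $m^{-1}g^{-1}$ is conjugate to $m^{-1}$. For either sign, then, $m^{\varepsilon}g^{\varepsilon}$ is conjugate to $m^{\varepsilon}$. Apply $\alpha$ and put $h=\alpha(g^{\varepsilon})$. We find that $m\ell^jh$ is conjugate to $m\ell^j$ and that $h^2=\ell^{\varepsilon\delta}$. Lemma \ref{Lemma Root} gives $j=0$.
\end{proof}

\subsection{The building block $N'$ and its fillings.}\label{Section Block}

We now turn to Theorem \ref{Theorem B}. Let $E(1)=\CP\#9\CPbar$ be the rational elliptic surface, and let $N$ be the exterior of a regular fiber. The manifold $N$ is simply connected, because the fibration has a section. Write the fiber as a product of circles $a\times b$, and write $\partial N=a\times b\times\gamma$, where $\gamma$ is the meridian of the fiber.

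Let $K$ be the trefoil. Knot surgery along a framed torus $R$ replaces $R\times D^2$ with $S^1\times(S^3\setminus\interior\nu(K))$, in such a way that the longitude of $K$ is glued to the meridian of $R$ \cite{FSKnots}. In a collar $a\times b\times\gamma\times[0,1]$ of $\partial N$, take the rim torus
\begin{equation*}R=a\times\{p\}\times\gamma\times\{\tfrac12\}\end{equation*}
with its product framing. Let $N'$ be the result of the knot surgery along $R$ that matches the $S^1$ factor with $a$ and the meridian of $K$ with $\gamma$. This is the rim surgery of Fintushel-Stern \cite{FSSurfaces}. We have $\partial N'=\partial N$.

\begin{lemma}\label{Lemma Block} The manifold $N'$ is simply connected. All its fillings are simply connected and non-spin, and $N'(\gamma)\approx E(1)$.\end{lemma}

\begin{proof} The group $\pi_1(N\setminus\nu(R))$ is normally generated by the meridian of $R$. The push-offs of $a$ and $\gamma$ are trivial in it, since they can be moved into the simply connected complement of the collar. The meridian of $K$ normally generates the knot group. Hence the whole group of $S^1\times(S^3\setminus\nu(K))$ dies in $\pi_1(N')$. This includes the longitude of $K$, which is the meridian of $R$. Therefore $N'$ and its fillings are simply connected.

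The diffeomorphism $N'(\gamma)\approx E(1)$ is from \cite{FSSurfaces}, and we recall the argument. In $N(\gamma)=E(1)$, the union of the collar and the filling is $a\times(b\times D^2)$. There $R=a\times c$, where $c$ is a $0$-framed unknot in a 3-ball in $b\times D^2$. The knot surgery replaces $\nu(c)$ with the exterior of $K$, matching the meridian of $K$ with the longitude of $c$. This operation turns a 3-ball into a 3-ball.

By Novikov additivity, every filling of $N'$ has the same signature as $N'(\gamma)$, namely $-8$. None of them is spin, by Rokhlin's theorem.
\end{proof}

The next argument goes back to Moishezon and Gompf \cite{Gompf}. We use the formulation in terms of round handles due to Baykur-Sunukjian \cite{BS}.

\begin{lemma}\label{Lemma Dissolve} For every primitive class $v\in\Z a\oplus\Z b$, there is an orientation-preserving diffeomorphism
\begin{equation*}N'(v)\#(S^2\times S^2)\approx E(1)\#(S^2\times S^2).\end{equation*}
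\end{lemma}

\begin{proof} Complete $v$ to a basis $u,v$ of $\Z a\oplus\Z b$, and write $\partial N'=u\times(v\times\gamma)$. Each of $N'(\gamma)$ and $N'(v)$ is the union of $N'$ and the product of the circle $u$ with a solid torus. The meridians $\gamma$ and $v$ of the two solid tori meet once. Hence the second solid torus is obtained from the first by an integral Dehn surgery on its core.

The product of the trace of this surgery with $u$ gives a cobordism from $N'(\gamma)$ to $N'(v)$. It consists of a single round handle $S^1\times D^2\times D^2$. Cutting $S^1$ into two arcs splits the round handle into a 5-dimensional 2-handle and a 3-handle. The level between these is obtained both from $N'(\gamma)$ and from $N'(v)$ by a surgery on one loop.

Surgery on a loop in a simply connected non-spin 4-manifold amounts to a connected sum with $S^2\times S^2$, for either framing \cite[Section 5.2]{GS}. The claim now follows from Lemma \ref{Lemma Block}.
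\end{proof}

\subsection{The ambient 4-manifold of Theorem \ref{Theorem B}.}\label{Section Ambient}

Let $Q$ be a pair of pants with oriented boundary $\gamma_1\sqcup\gamma_2\sqcup\gamma_3$. Gluing a copy of $N$ to each boundary component of $a\times b\times Q$ gives the elliptic surface $E(3)$. Here the gluing maps are products that are the identity on $a\times b$. With the same gluing maps, we attach copies $N'_1$ and $N'_2$ of $N'$ over $\gamma_1$ and $\gamma_2$, and define
\begin{equation}\label{Manifold W}W=N'_1\cup(a\times b\times Q)\cup N'_2,\qquad\partial W=a\times b\times\gamma_3.\end{equation}
The manifold $W$ is simply connected, because $N'$ is and because $a,b,\gamma_1,\gamma_2$ generate the fundamental group of $a\times b\times Q$.

\begin{proposition}\label{Proposition Ambient} For every primitive class $v\in\Z a\oplus\Z b$, there is a diffeomorphism
\begin{equation*}W(v)\approx E(1)\#E(1)\#(S^2\times S^2)\approx3\CP\#19\CPbar.\end{equation*}
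\end{proposition}

\begin{proof} Choose a basis $u,v$ as before, so that $a\times b\times Q=u\times(v\times Q)$. The 3-manifold $v\times Q$ is the exterior of the link in $S^3$ formed by an unknot and two of its meridians. We let $v\times\gamma_3$ be the torus around the unknot. The circle $v$ is then the meridian of the unknot and the longitude of the other two components.

Filling $v\times\gamma_3$ along $v$ leaves the exterior of a two-component unlink. This is the connected sum of two solid tori, and in each of them $v$ bounds a disk. Taking the product with $u$ and gluing in $N'_1$ and $N'_2$, we obtain
\begin{equation}\label{Circle Sum}W(v)=\big(N'(v)\setminus\interior(S^1\times D^3)\big)\cup_{S^1\times S^2}\big(N'(v)\setminus\interior(S^1\times D^3)\big).\end{equation}

Since $N'(v)$ is simply connected, each half of (\ref{Circle Sum}) is $N'(v)\#(D^2\times S^2)$. Two copies of $D^2\times S^2$ glued along their boundaries form an $S^2$-bundle over $S^2$ \cite{Gluck}. As $N'(v)$ is non-spin, the two such bundles give the same connected sum. Therefore
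\begin{equation*}W(v)\approx N'(v)\#N'(v)\#(S^2\times S^2).\end{equation*}
We conclude by applying Lemma \ref{Lemma Dissolve} twice.
\end{proof}

\subsection{Diffeomorphisms of the exterior.}\label{Section SW}

We use the following two results. The Seiberg-Witten invariant of a closed 4-manifold $X$ is written as an element $\mathcal{SW}_X$ of the group ring of $H_2(X;\Z)$, and $t_R$ denotes the group element given by the class of a surface $R$.

\begin{theorem}[Fintushel-Stern {\cite{FSKnots}, \cite[Lecture 3]{FSSix}}]\label{Theorem Knot Surgery} Let $X$ be a closed simply connected 4-manifold with $b_2^+>1$. Let $R\subset X$ be a torus of self-intersection zero with simply connected complement. The result $X_K$ of a knot surgery along $R$ is simply connected and
\begin{equation*}\mathcal{SW}_{X_K}=\mathcal{SW}_X\cdot\Delta_K(t_R^2),\end{equation*}
where $\Delta_K$ is the symmetrized Alexander polynomial of $K$.
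\end{theorem}

Here $H_2(X_K;\Z)$ is identified with $H_2(X;\Z)$ by the degree one map that collapses the knot exterior to a solid torus and is the identity elsewhere.

\begin{theorem}[{\cite{Matumoto}, \cite[Theorem 8.3.11]{GS}}]\label{Theorem Extension} Every orientation-preserving diffeomorphism of $\partial N$ extends over $N$.\end{theorem}

\begin{proposition}\label{Proposition Rigid} Let $\varphi:W\to W$ be a diffeomorphism. Then its action on $H_1(\partial W;\Z)$ preserves the subgroups $\Z a$ and $\Z a\oplus\Z b$.\end{proposition}

\begin{proof} The signature of $W$ is $-16$, so $\varphi$ preserves the orientation. By Theorem \ref{Theorem Extension}, it extends to a diffeomorphism $\Phi$ of the closed manifold $\widehat W=W\cup N$. This manifold is obtained from $E(3)$ by knot surgeries along two tori $R_1$ and $R_2$, which are parallel to $a\times\gamma_1$ and $a\times\gamma_2$. Put $F=a\times b$ and $R_3=b\times\gamma_3$.

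We first construct three immersed spheres in $E(3)$. The curves $a$ and $b$ bound immersed disks in each copy of $N$, away from the collars. For $i=1,2$, join the disks bounded by $b$ in the $i$-th and in the third copy by an annulus $b\times(\text{arc})$. The resulting sphere $S_i$ meets $R_i$ transversally in one point and misses $R_{3-i}$. It also satisfies $S_i\cdot F=S_i\cdot R_3=0$. The same construction with the curve $a$, joining the first and the third copy, gives a sphere $S_3$ with $S_3\cdot R_3=\pm1$ and $S_3\cdot F=0$.

The class of $F$ has infinite order. Pairing a linear relation with $S_1$, $S_2$ and $S_3$ in turn shows that
\begin{equation}\label{Independent}[F],\ [R_1],\ [R_2],\ [R_3]\quad\text{are linearly independent in }H_2(E(3);\Q)=H_2(\widehat W;\Q).\end{equation}

The sphere $S_1$ also shows that $R_1$ has simply connected complement in $E(3)$. The sphere $S_2$ survives the knot surgery along $R_1$, and it shows the same for $R_2$ in the resulting manifold. We can therefore apply Theorem \ref{Theorem Knot Surgery} twice. Starting from $\mathcal{SW}_{E(3)}=t_F-t_F^{-1}$, we get
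\begin{equation*}\mathcal{SW}_{\widehat W}=(t_F-t_F^{-1})(t_{R_1}^2-1+t_{R_1}^{-2})(t_{R_2}^2-1+t_{R_2}^{-2}).\end{equation*}
Thus the basic classes of $\widehat W$ are the eighteen classes
\begin{equation}\label{Basic Classes}\pm[F]+2i[R_1]+2j[R_2],\qquad i,j\in\{-1,0,1\}.\end{equation}

The linear map $\Phi_*$ permutes the classes (\ref{Basic Classes}), so it preserves their convex hull, which is a parallelepiped. An edge parallel to $[F]$ contains two basic classes, while an edge parallel to $[R_1]$ or $[R_2]$ contains three. Hence $\Phi_*$ preserves the line $\Q[F]$ and the plane $\Q[R_1]\oplus\Q[R_2]$.

The group $H_2(\partial W;\Z)=\bigwedge^2H_1(\partial W;\Z)$ has the basis $a\wedge b$, $a\wedge\gamma_3$, $b\wedge\gamma_3$. Since $\gamma_1+\gamma_2+\gamma_3=0$ in $H_1(Q;\Z)$, the inclusion into $\widehat W$ sends this basis to
\begin{equation*}[F],\qquad-[R_1]-[R_2],\qquad[R_3].\end{equation*}
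By (\ref{Independent}), the preimage of the invariant line is $\Z(a\wedge b)$, and the preimage of the invariant plane is $\Z(a\wedge\gamma_3)$. So $\varphi_*$ preserves $a\wedge b$ and $a\wedge\gamma_3$ up to sign. It follows that $\varphi_*$ preserves the subgroups $\Z a\oplus\Z b$ and $\Z a\oplus\Z\gamma_3$ of $H_1(\partial W;\Z)$, and hence their intersection $\Z a$.
\end{proof}

\subsection{Topological isotopy.}\label{Section Isotopy}

As in \cite[Section 3.6]{BBMT}, we use the work of Wall to adjust the identifications of the ambient manifolds. The results we need are the following.

\begin{itemize}
\item If the rank of a unimodular form exceeds the absolute value of its signature by at least four, then its isometry group acts transitively on the primitive vectors of a given square and type (characteristic or not) \cite{WallForms}.
\item If $M$ is a closed simply connected 4-manifold with indefinite intersection form, then every isometry of the intersection form of $M\#(S^2\times S^2)$ is induced by a diffeomorphism \cite[Theorem 2]{WallDiffeos}.
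\item In a closed simply connected 4-manifold, two homologous closed connected oriented surfaces of the same genus with simply connected complements are topologically isotopic \cite{Boyer}; see also \cite{Sunukjian}.
\end{itemize}

\begin{proposition}\label{Proposition Isotopy} The diffeomorphisms $\phi_v:W(v)\to3\CP\#19\CPbar$ of Proposition \ref{Proposition Ambient} can be chosen so that the tori $\phi_v(T_v)$ are pairwise topologically isotopic.\end{proposition}

\begin{proof} Orient the cores arbitrarily. Each class $[T_v]$ has square zero, and it is primitive because $W$ is simply connected. As $W(v)$ is not spin, the class $[T_v]$ is characteristic exactly when $W$ is spin. Its type is therefore independent of $v$.

The intersection form of $E(1)\#E(1)\#(S^2\times S^2)$ has rank $22$ and signature $-16$. By the two theorems of Wall, we can compose each $\phi_v$ with a diffeomorphism so that all the tori $\phi_v(T_v)$ are homologous. Their complements are simply connected, so the third result applies.
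\end{proof}

\section{Proofs}\label{Section Proofs}

\subsection{Proof of Theorem \ref{Theorem A}}

Let $V$ be the manifold of Section \ref{Section Sphere}, and let $Y=X\#V$ be an interior connected sum. Proposition \ref{Proposition Sphere} gives diffeomorphisms $Y(v_k)\approx X\#S^4\approx X$ for all $k\geq0$. We define $T_k\subset X$ to be the image of the core of $Y(v_k)$. It lies in a 4-ball, and its exterior is $Y$. This proves the first clause.

By Lemma \ref{Lemma Moishezon}, we have $\pi_1(Y)=\pi_1(X)*\pi$. The peripheral subgroup is generated by $m$ and $\ell$, and the slope $v_k$ represents $m\ell^k$. Suppose that $T_k$ and $T_{k'}$ are topologically equivalent. Lemma \ref{Lemma Necessary} then provides an automorphism of $\pi_1(Y)$ that preserves the peripheral subgroup and sends $m\ell^k$ to $(m\ell^{k'})^{\pm1}$. Proposition \ref{Proposition Meridians} gives $k=k'$, which is the second clause.
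\hfill$\square$

\subsection{Proof of Theorem \ref{Theorem B}}

Let $W$ be the manifold (\ref{Manifold W}). For $n\geq0$, take the slope $v=a+nb$ and define $T'_n=\phi_v(T_v)$, with $\phi_v$ as in Proposition \ref{Proposition Isotopy}. These tori have self-intersection zero, and each has the simply connected manifold $W$ as its exterior. They are pairwise topologically isotopic by the choice of $\phi_v$. This proves the first two clauses.

Suppose that $T'_n$ and $T'_{n'}$ are smoothly equivalent. By Lemma \ref{Lemma Necessary}, there is a diffeomorphism $\varphi$ of $W$ with
\begin{equation*}\varphi_*(a+nb)=\pm(a+n'b).\end{equation*}
By Proposition \ref{Proposition Rigid}, the map $\varphi_*$ induces an automorphism of $(\Z a\oplus\Z b)/\Z a\cong\Z$. This automorphism is $\pm1$, and it sends $n$ to $\pm n'$. Hence $n=n'$, which is the third clause.
\hfill$\square$

\end{document}
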